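\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage{hyperref}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\HH{\mathbb H}
\def\Pol{\mathcal P}
\def\eps{\epsilon}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem*{mthm}{Main Theorem}
\theoremstyle{remark}
\newtheorem{rema}[theo]{\bf Remark}
\newtheorem{defi}[theo]{\bf Definition}

\title[On the interior of the Newhouse set]{On the interior of the Newhouse set near every dissipative Shilnikov loop}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every three-dimensional vector field with a dissipative Shilnikov loop is a $C^\infty$-limit of open sets of vector fields, all of which have infinitely many periodic sinks.
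\end{abstract}
\maketitle

\section*{Introduction}
Palis conjectured~\cite{Pa00} that a $C^r$-dense set of diffeomorphisms and flows have finitely many attractors, and that the same holds at almost every parameter of a typical family. The main known obstacle is the \emph{Newhouse phenomenon}. Near any surface diffeomorphism with a dissipative homoclinic tangency, there is an open set in which a generic map has infinitely many sinks~\cite{Ne74,Ne79}. A generic set can be very small, and so one would like to know the actual size of the \emph{Newhouse set} $\mathcal N$ of systems with infinitely many sinks.

Tedeschini-Lalli and Yorke~\cite{TLY}, and then Gorodetski and Kaloshin~\cite{GK}, showed that infinitely many sinks of bounded combinatorial complexity occur with probability zero. Berger and De Simoi~\cite{BDS} proved that $\mathcal N$ meets a generic dissipative unfolding in a set of Hausdorff dimension at least $1/2$, and suggested that more complicated sinks could make it larger. Berger~\cite{Be16} then found locally generic families with infinitely many sinks at every parameter. Berger and Biebler~\cite{BB} recently obtained almost every parameter for $C^\infty$-generic families of surface endomorphisms. These examples use the expansion of some two-dimensional areas. In the dissipative case, Mints and Turaev~\cite{MT} obtained a locally dense set of families which meet $\mathcal N$ in an open set. All these results leave open whether a small perturbation can always restore the finiteness of the number of sinks.

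For dissipative flows in dimension three, the classical source of chaos is a homoclinic loop to a saddle-focus~\cite{Sh65}. Ovsyannikov and Shilnikov~\cite{OS87,OS91} proved that $\mathcal N$ is dense among the systems with such a loop. Their bifurcations were studied further in~\cite{GTGN}, and the frequency of their attractors in~\cite{Ho02}.

In this paper we prove that \emph{every} dissipative Shilnikov loop lies in the closure of the \emph{interior} of $\mathcal N$. Hence, in high regularity, finiteness of attractors is not dense among volume-contracting three-dimensional flows, and it is not typical in any sense.

The idea is to apply the Newhouse construction to renormalization itself. The passage near a saddle-focus is scale invariant, and so a semigroup of renormalization operators acts on the global transition maps. Such operators appear in the study of homoclinic doubling~\cite{KKO,HY}. We show that, for an open and dense set of eigenvalues, the semigroup contains an operator with an \emph{attracting} fixed point. Every vector field in its basin is infinitely renormalizable and has a sink at each level.

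There are two ingredients. The first (Proposition~\ref{p_arcs}) provides degenerate homoclinic orbits of renormalization for a dense set of eigenvalues. It uses subsidiary loops of the kind studied in~\cite{EFF,GTGN}. The second (Lemma~\ref{l_lower}) uses these orbits to trade expansion for contraction. It is inspired by the creation of sinks at a tangency~\cite{Ne74,PV} and by the mixing of Lyapunov exponents in~\cite{BoBo}, although here only two real numbers can be perturbed.

Section~\ref{s_statement} states the Main Theorem and reduces it to three results. These are proved in Section~\ref{s_proof}, Section~\ref{s_flows} and Appendix~\ref{s_app}.

\section{Statement of the Main Theorem}\label{s_statement}
\subsection{Main definitions}
We consider $C^\infty$ vector fields on an orientable $3$-manifold, with the topology of $C^\infty$ convergence on compact sets. A \emph{sink} is a hyperbolic attracting periodic orbit, and
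\[\mathcal N:=\{V:\ V\text{ has infinitely many sinks}\}.\]
Let $O$ be a zero of $V$ whose eigenvalues are, up to a positive factor, $1$ and $-\rho\pm i\omega$, with $\rho,\omega>0$. We call $\lambda=(\rho,\omega)$ the \emph{parameter} of $V$. An orbit homoclinic to $O$ is a \emph{Shilnikov loop} if $\rho<1$. It is \emph{dissipative} if $\operatorname{div}V(O)<0$, that is, if $\rho>1/2$. From now on, $\lambda\in(1/2,1)\times(0,\infty)$.

A \emph{linearizing chart} is a chart $(x,\zeta)\in\R\times\C$, defined near the box $\{|x|\le1,\ |\zeta|\le1\}$, in which, up to a constant change of time,
\[\dot x=x,\qquad \dot\zeta=-(\rho+i\omega)\zeta .\]
We use Sternberg's theorem in the following form (see~\cite{St58,Sell,PT93}). If $\rho$ is irrational, there is no resonance and $V$ has a $C^\infty$ linearizing chart. Moreover, for every $N$ there is $r$ such that any field $C^r$-close to $V$ has a $C^N$ linearizing chart which is $C^N$-close to that of $V$.

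The \emph{entry section} is $\{|\zeta|=1\}$, with coordinates $(x,y)$, where $\zeta=e^{iy}$. The \emph{exit section} is $\{x=1\}$, with coordinate $\zeta$. For $0<x<1$, the passage from the first to the second is
\[E(x,y)=x^{\rho+i\omega}e^{iy}.\]

\begin{defi}
A map $\Gamma=(X,Y)$ from a neighborhood of $0\in\C$ to $\R^2$ is a \emph{transition of scale $t>0$} if, for some $y_0$, the orbit of the exit point $t^{\rho+i\omega}e^{iy_0}\zeta$ reaches the entry point $(tX(\zeta),y_0+Y(\zeta))$, after a positive time which depends continuously on $\zeta$.
\end{defi}

These rescalings preserve $E$. Put $\kappa:=e^{2\pi/\omega}$ and
\[
\mathbf Z\Gamma(\zeta):=\big(\kappa X(\kappa^{-\rho}\zeta),Y(\kappa^{-\rho}\zeta)\big),\qquad
\mathbf T_p\Gamma:=\Gamma\circ(E\circ\Gamma)^{p-1}.
\]
If $\Gamma$ is a transition of scale $t$, then $\mathbf Z\Gamma$ is a transition of scale $t/\kappa$. Also $\mathbf T_p\Gamma$ is a transition of scale $t$, provided that $E$ is only used at points with $0<x<1/t$.

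On the maps $\Gamma_G(\zeta):=(G(\re\zeta),0)$, these operators reduce to
\[
ZG(z):=\kappa G(\kappa^{-\rho}z),\qquad T_pG:=G\circ(S\circ G)^{p-1},
\]
where
\[S(x):=x^\rho\cos(\omega\log x).\]
Since $S(\kappa x)=\kappa^\rho S(x)$, we have $ZT_p=T_pZ$. Clearly $T_pT_q=T_{pq}$.

Given $R>0$, let $\HH$ be the Hilbert space of real power series $G=\sum g_jz^j$ with $\sum g_j^2R^{2j}<\infty$. Let $\Pol_i\subset\HH$ be the space of polynomials of degree less than $i$.

\begin{defi}\label{d_word}
For $n,p\ge1$ we have $Z^nT_pG(z)=\kappa^nx_p$, where $x_1=G(\kappa^{-n\rho}z)$ and $x_{l+1}=G(S(x_l))$. The \emph{move} $Z^nT_p$ is defined at $G\in\HH$ if, for $|z|\le R$ and $1\le l<p$,
\[\re x_l>0,\qquad |S(x_l)|<R/2,\qquad |\partial_z(x_l^{\rho+i\omega})|<1/2 .\]
A \emph{word} is a finite composition of moves.
\end{defi}

If the first two inequalities hold at $z=0$, the move is defined for all large $n$. A word is analytic in $(G,\lambda)$ on an open set, and its derivative in $G$ is compact.

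\begin{defi}\label{d_good}
A parameter is \emph{good} if, for some $R$, there are words $\Phi,\Phi_0,\Phi_1$ such that:
\begin{enumerate}[(a)]
\item $\Phi$ has a fixed point $G_*$, the spectral radius of $D\Phi(G_*)$ is less than $1$, and $G_*'$ does not vanish on $[-R/2,R/2]$;
\item $\Phi_0$ sends some affine map $G_0$ into the basin of $G_*$;
\item the map $\Phi_1(G_*)\circ S$ has a hyperbolic attracting fixed point $x>0$, with $|S(x)|<R/2$.
\end{enumerate}
\end{defi}

\subsection{Main results}
\begin{mthm}
Let $V$ be a vector field with a dissipative Shilnikov loop. Then every $C^\infty$-neighborhood of $V$ contains a non-empty open subset of $\mathcal N$.

More precisely, it contains a field $V'$ such that, for some finite $r$, every vector field $C^r$-close to $V'$ has infinitely many sinks.
\end{mthm}

\begin{rema}
No genericity is assumed. The sinks that we construct follow the loop, and for such sinks the range of $\rho$ is optimal. If $\rho<1/2$, no nearby system has a sink near the loop~\cite{OS91}. If $\rho>1$, at most one periodic orbit bifurcates from it~\cite{SSTC}.
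\end{rema}

\begin{coro}\label{c_poly}
There are $r<\infty$ and a polynomial vector field on $\R^3$, which points into the unit ball and has negative divergence there, such that every $C^r$-close field has infinitely many sinks in this ball. In particular, on every $3$-manifold, the flows with finitely many attractors are neither $C^r$-dense nor $C^\infty$-dense.
\end{coro}
\begin{proof}
Consider the fields $-\frac16\mathrm{id}+\operatorname{curl}A$, with $A$ supported in the open unit ball. Choose $A$ near $0$ so that the field is linear there, with eigenvalues $1$ and $-3/4\pm i$. The values of $\operatorname{curl}A$ along an embedded compact arc can be prescribed freely, through the normal derivatives of $A$. So we can join a local unstable separatrix to an orbit of the local stable manifold. Now apply the Main Theorem and approximate $V'$ by a polynomial field.
\end{proof}

The core of the proof of the Main Theorem is one-dimensional.

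\begin{prop}\label{p_good}
The set of good parameters is open and dense in $(1/2,1)\times(0,\infty)$.
\end{prop}

The next two results relate it to flows. By a \emph{rectangle} we mean a compact rectangle of $\C$, centered at $0$, with sides parallel to the axes.

\begin{theo}\label{t_stable}
Let $\lambda_*$ be good, and let $G_0$ be as in Definition~\ref{d_good}. There exist $N$, $\eta>0$ and a rectangle $D$ with the following property. Suppose that a vector field has a $C^{N+1}$ linearizing chart, a parameter $\eta$-close to $\lambda_*$, and a transition of scale less than $\eta$ which is $\eta$-close to $\Gamma_{G_0}$ in $C^{N+1}(D)$. Then it has infinitely many sinks.
\end{theo}

\begin{theo}[Rescaling]\label{t_entry}
Let $V$ have a dissipative Shilnikov loop, with $\rho$ irrational. Let $G_0$ be affine, let $D$ be a rectangle and let $N\ge2$. Then there are fields arbitrarily $C^\infty$-close to $V$, and equal to $V$ near the box, with a transition of arbitrarily small scale which is arbitrarily close to $\Gamma_{G_0}$ in $C^N(D)$.
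\end{theo}

\begin{proof}[Proof of the Main Theorem]
Perturb the linear part of $V$ so that the parameter is good and $\rho$ is irrational. Restore the loop by a small perturbation in a flow box. Theorem~\ref{t_entry} then gives a nearby field $V'$ which satisfies the hypotheses of Theorem~\ref{t_stable}. By Sternberg's theorem, these hypotheses are $C^r$-open for some $r$.
\end{proof}

\section{Proof of Proposition~\ref{p_good}}\label{s_proof}
Openness follows from the implicit function theorem. We fix a small open set $U$ of parameters and look for a good parameter in it. The radius $R$ will be fixed in Subsection~\ref{ss_arcs}.

\subsection{Saddles and connections}
Consider the open convex cone
\[\mathcal C:=\{\sigma\in\R^5:\ \sigma_1>\sigma_2>0>\sigma_3>\sigma_4>\sigma_5\}.\]
Let $g(\sigma)$ be the smallest of the five differences in this chain of inequalities.

A \emph{saddle} is a fixed point $P$ of a word $F$ such that, for some $\sigma\in\mathcal C$, the operator $DF(P)$ has four simple real eigenvalues of moduli $e^{\sigma_1},\dots,e^{\sigma_4}$, and all its other eigenvalues have modulus at most $e^{\sigma_5}$. We call $\sigma$ a \emph{spectrum} of $P$.

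For $i\le4$, the exterior power $\Lambda^iDF(P)$ has a simple dominant eigenvalue $M_i$. Let $r_i$ and $\ell_i$ be right and left eigenvectors with $\langle\ell_i,r_i\rangle=1$. For $x\in W^u_{\rm loc}(P)$ and $x'\in W^s_{\rm loc}(P)$, put
\[
r_i(x):=\lim_n M_i^{-n}\Lambda^iDF^n(F^{-n}x)\,r_i,\qquad
\ell_i(x'):=\lim_n M_i^{-n}\,\ell_i\circ\Lambda^iDF^n(x').
\]
These limits exist and are Lipschitz, because $F$ contracts $W^s_{\rm loc}$ and $F^{-1}$ contracts $W^u_{\rm loc}$.

\begin{defi}
A \emph{connection} from a saddle $P$ to a saddle $P'$ is a word $W$ together with a point $x\in W^u_{\rm loc}(P)$ such that $Wx\in W^s_{\rm loc}(P')$. Its \emph{angles} are
\[a_i:=\langle\ell_i'(Wx),\Lambda^iDW(x)\,r_i(x)\rangle,\qquad 1\le i\le4 .\]
\end{defi}

The connection is transverse if and only if $a_2\ne0$. By composing $W$ with iterates of the two words, we can bring $x$ and $Wx$ as close as we wish to the saddles. This multiplies the angles by non-zero constants.

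The fixed point $0$ of the linear map $Z$ is a saddle, with spectrum proportional to
\begin{equation}\label{e_base}
(1,\ 1-\rho,\ 1-2\rho,\ 1-3\rho,\ 1-4\rho).
\end{equation}
Its unstable manifold is the plane $\Pol_2$ of affine maps, and its stable manifold is $\{g_0=g_1=0\}$. The angles of a connection from $0$ to $0$ are the leading principal minors of $DW$ in the basis $(z^j)_j$.

A saddle is \emph{linked} if it has a connection from $0$ and a connection to $0$, all of whose angles are non-zero. This is an open condition on the parameter. The saddle $0$ is linked.

Near a saddle $P$ we use coordinates $(u,s)$, with $u\in\R^2$, which depend smoothly on $\lambda$ and in which $W^u_{\rm loc}=\{s=0\}$ and $W^s_{\rm loc}=\{u=0\}$. Let $\mathcal B$ be a small product of balls for an adapted norm. We can assume that $\langle\ell_i(s),r_i(u)\rangle>1/2$ and $\|DF\|\le e^{2\sigma_1}$ on $\mathcal B$. Put $g=g(\sigma)$ and $\eps_N:=e^{-gN/4}$.

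\begin{lemm}\label{l_passage}
For $(u,s)\in\mathcal B$, there is a unique orbit $y_0,\dots,y_N$ of $F$ in $\mathcal B$ with $s(y_0)=s$ and $u(y_N)=u$. Moreover:
\begin{enumerate}[(i)]
\item $u(y_0)=O(e^{-\sigma_2N/2})$ and $s(y_N)=O(e^{\sigma_3N/2})$, in the $C^1$-norm as functions of $(u,s,\lambda)$;
\item $\Lambda^iDF^N(y_0)=M_i^N\big(r_i(u)\otimes\ell_i(s)+O(\eps_N)\big)$ for $i\le4$;
\item $\|\Lambda^5DF^N(y_0)\|\le e^{N(\sigma_1+\dots+\sigma_5+o(1))}$.
\end{enumerate}
\end{lemm}
\begin{proof}
Existence, uniqueness and (i) are the usual solution, by contraction, of the boundary value problem near a hyperbolic fixed point (see~\cite{SSTC}). The same argument shows that $y_n$ is $O(e^{-0.9g(N-n)})$-close to $F^n(0,s)$ and $O(e^{-0.9gn})$-close to $F^{n-N}(u,0)$. Thus $\sum_n\|DF(y_n)-DF(P)\|$ is bounded. This gives (iii), and shows that products of consecutive operators $M_i^{-1}\Lambda^iDF(y_n)$ are uniformly bounded.

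To get (ii), cut the product into thirds. Up to $O(\eps_N)$, the middle third is $r_i\otimes\ell_i$, the first third is the product along the forward orbit of $(0,s)$, and the last third is the product along the backward orbit of $(u,0)$.
\end{proof}

\subsection{Five arcs of quadratic maps}\label{ss_arcs}
Put $\nu:=\rho^2+\omega^2$ and $\gamma:=3-2\rho\in(1,2)$. The function $S$ solves $x^2S''-(2\rho-1)xS'+\nu S=0$. It has a local maximum at $c_*:=\exp(\omega^{-1}\arctan(\rho/\omega))$, where
\[
z_1:=S(c_*)=\frac{\omega c_*^\rho}{\sqrt\nu},\qquad S''(c_*)=-\frac{\nu z_1}{c_*^2},\qquad S'''(c_*)=-\frac\gamma{c_*}S''(c_*).
\]
Let $\Sigma_p$ be the set of $G\in\Pol_3$ such that $T_pG(0)=(T_pG)'(0)=0$. Let $m_i(G)$ be the $i$-th leading principal minor of $DT_p(G)$, acting on Taylor coefficients at $0$.

\begin{lemm}\label{l_arcs}
For $1\le j\le5$, there are $p\in\{2,3\}$ and an arc $\mathcal A_j=(G_t)_{t\in[-1,1]}$ in $\Sigma_p$, depending continuously on $\lambda\in U$, with the following properties.
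\begin{enumerate}[(i)]
\item The coefficient $w(G_t)$ of $z^2$ does not vanish, and the two equations of $\Sigma_p$ have rank two at $G_t$.
\item For $i\le4$ with $i\ne j$, the minor $m_i$ does not vanish on $\mathcal A_j$.
\item For $j\le4$, the minor $m_j$ has opposite signs at the ends of $\mathcal A_j$.
\item For $j=5$, every $G_t\circ S$ has a hyperbolic attracting fixed point.
\end{enumerate}
\end{lemm}
\begin{proof}
Let $G=c_*+kz+wz^2$. Write $T_pG=\Theta\circ S\circ G$, where $\Theta$ is the germ of $T_{p-1}G$ at $z_1$. Assume that $\Theta(z_1)=0$, so that $G\in\Sigma_p$, and that $k\Theta'(z_1)\ne0$. A variation $\phi=\sum\phi_jz^j$ of $G$ produces a variation $\delta\Theta$ of $\Theta$, and
\[DT_p(G)\phi=\delta\Theta(S\circ G)+\Theta'(S\circ G)\,S'(G)\,\phi .\]
If $\delta\Theta(z_1)=0$, then with $y=kz+wz^2$ and $A(\phi):=\delta\Theta'(z_1)/\Theta'(z_1)$, this equals
\[\Theta'(S\circ G)\,S'(G)\Big[\phi+A(\phi)\Big(\frac y2+\frac{\gamma y^2}{12c_*}\Big)+O(z^3)\Big].\]
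The factor before the bracket has a simple zero at $0$. Put $B:=w/2+\gamma k^2/(12c_*)$. The first four coefficients of $DT_p(G)\phi$ are therefore obtained, by an invertible lower triangular matrix, from the linear forms
\[
L_1=\delta\Theta(z_1),\qquad L_2=\phi_0,\qquad L_3=\phi_1+\tfrac k2A(\phi),\qquad L_4=\phi_2+BA(\phi).
\]
So we may replace $m_i$ by the determinant $D_i$ of $(L_1,\dots,L_i)$ on $\Pol_i$.

\smallskip\noindent\emph{The arcs $\mathcal A_3$, $\mathcal A_4$, $\mathcal A_5$.}
Take $p=2$, so that $\Theta=G$, and
\[G=c_*(1-z/z_1)(1-qz/z_1),\qquad 0<q<1 .\]
Here $L_1=\phi(z_1)$, so $D_1D_2\neq0$. To compute the other two determinants, rescale both variables so that $c_*=1$ and $z_1=-1$. Then $k=1+q$, $w=q$ and $A(\phi)=\phi'(-1)/(1-q)$. The common kernel of $L_1$ and $L_2$ in $\Pol_4$ is spanned by $z(z+1)$ and $z(z+1)^2$. Evaluating $L_3$ and $L_4$ on these, we find, up to non-zero factors,
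\[D_3=1-3q,\qquad D_4=\gamma(1+q)^2-18q .\]
Thus $D_3$ has a simple zero at $1/3$, where $D_4<0$, and $D_4$ has a simple zero in $(0,1/3)$. Small neighborhoods of these zeros give $\mathcal A_3$ and $\mathcal A_4$.

The critical point $\kappa^lc_*$ of $S$ is fixed by $G\circ S$ when
\[q=\kappa^{-l\rho}+\frac{\kappa^{l(1-\rho)}}{\kappa^{l\rho}-1}.\]
Since $\rho>1/2$, this number is small and positive for a large integer $l$. A small neighborhood of it gives $\mathcal A_5$.

\smallskip\noindent\emph{The arcs $\mathcal A_1$, $\mathcal A_2$.}
Take $p=3$ and $d:=\kappa^{-l}c_*$, with $l$ large. For $x$ near $d$, put $z_2:=S(x)$ and let $G$ be the quadratic map with
\[G(0)=c_*,\qquad G(z_1)=x,\qquad G(z_2)=0 .\]
We use $\mu:=(G\circ S)'(x)$ as a coordinate on this curve, in the range $|\mu|\le2$. As $l\to\infty$, we have $z_2\sim\kappa^{-l\rho}z_1\asymp d^\rho$ and
\begin{equation}\label{e_asymp}
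k\sim G'(z_2)\sim-G'(z_1)\sim-\frac{c_*}{z_2},\qquad w\sim\frac{c_*}{z_1z_2},\qquad (G\circ S)''(x)\sim\frac{c_*\nu}{d^2}.
\end{equation}
Since $\Theta=G\circ S\circ G$, for $\mu\ne0$ we have
\[
L_1=\phi(z_2)+\mu\phi(z_1),\qquad
A(\phi)=\frac{\phi'(z_1)}{G'(z_1)}+\frac{\phi'(z_2)}{G'(z_2)}+\frac{(G\circ S)''(x)}{\mu}\,\phi(z_1).
\]
Hence $D_1=1+\mu$ and $D_2=-(z_2+\mu z_1)$. They have simple zeros at the distinct points $\mu=-1$ and $\mu=-z_2/z_1$. It remains to check that $D_3D_4\ne0$ at these two points.

The common kernel of $L_1$ and $L_2$ in $\Pol_4$ is spanned by $\psi:=z(z-z_1)(z-z_2)$ and by a polynomial $\phi\in\Pol_3$. We can take $\phi=z(z-z_1-z_2)$ at the first point, and $\phi=z$ at the second. In both cases $|A(\phi)|\gtrsim z_2d^{-2}$, while $A(\psi)=O(z_2)$. So $|L_3(\phi)|\gtrsim d^{-2}$, and $D_3\ne0$. The determinant of $(L_3,L_4)$ on $(\phi,\psi)$ is
\[A(\phi)\big(\tfrac k2\psi_2-B\psi_1\big)+A(\psi)\big(B\phi_1-\tfrac k2\phi_2\big)+O(1).\]
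By~\eqref{e_asymp}, $\frac k2\psi_2-B\psi_1\sim(6-\gamma)c_*z_1/(12z_2)$. The first term is thus at least of order $d^{-2}$, and the second is $O(1/z_2)=O(d^{-\rho})$. Therefore $D_4\ne0$.
\end{proof}

We now fix $R$ so that $R/2$ exceeds $z_1$ and the values of $|S|$ at the fixed points given by (iv), for all $\lambda\in U$. The integer $l$ used for $\mathcal A_1$ can still be increased without changing $R$.

\subsection{Degenerate homoclinic connections}
The above arcs consist of quadratic maps, whereas the unstable manifold of $0$ consists of affine ones. We go from the latter to the former by means of a triple loop.

Fix a compact segment $\{\rho_0\}\times I\subset U$. For large $n$, choose an integer $m=m(n)$ so that
\[\tau(\rho):=\pi(n+\tfrac12)(3+\rho)-2\pi m(2\rho-1)\]
stays bounded at $\rho_0$. The slope of $\tau$ is of order $-n$. We use $(\tau,\omega)$ as parameters, with $\tau$ in any fixed bounded interval, so that $\rho\to\rho_0$ as $n\to\infty$. Let $C(\omega)$ be the value of $\omega\nu/(2z_1^3c_*^2)$ at $(\rho_0,\omega)$.

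\begin{lemm}\label{l_triple}
There are local coordinates $(\alpha,\beta)\mapsto G_{\alpha\beta}$ on $\Pol_2$, depending on $n$ and $\lambda$, such that the following holds as $n\to\infty$, for bounded $(\alpha,\beta,\tau)$ and $\omega\in I$. The slope of $G_{\alpha\beta}$ tends to infinity, the move $Z^mT_3$ is defined at $G_{\alpha\beta}$, and:
\begin{enumerate}[(i)]
\item $Z^mT_3G_{\alpha\beta}=(-1)^nC(\omega)e^{\tau/\omega}\big((z+\alpha)^2+\beta\big)+o(1)$, in the $C^1$-norm as a function of $(\alpha,\beta,\tau,\omega)$;
\item for $i\le4$, the derivative of $Z^mT_3$ at $G_{\alpha\beta}$ is injective on $\Pol_i$, and the image of $\Pol_i$ converges to $\Pol_i$.
\end{enumerate}
\end{lemm}
\begin{proof}
Let $\xi:=e^{\pi(n+1/2)/\omega}$. Then $S(\xi)=0$ and $S'(\xi)=-(-1)^n\omega\xi^{\rho-1}$. For $c$ near $c_*$, the equation $c+kS(c+kz_1)=0$ has a solution $k(c)=\xi/z_1+O(1)$. Put $\eps:=k(c_*)\kappa^{-m\rho}$. Since $\tau$ is bounded, $\kappa^{m(2\rho-1)}\asymp\xi^{3+\rho}$. Since $\rho(3+\rho)\ge4(2\rho-1)$, it follows that $\eps=O(\xi^{-3})$. Define $G_{\alpha\beta}=c+kz$ by
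\[c=c_*+\eps\alpha,\qquad k=k(c)\Big(1+\eps^2\beta\,\frac{S''(c_*)}{2z_1}\Big).\]
With $x_1,x_2,x_3$ as in Definition~\ref{d_word}, Taylor's formula gives in turn
\begin{align*}
x_1&=c_*+\eps\,(z+\alpha+O(1/\xi)),\\
x_2&=c+k(c)z_1+\tfrac12kS''(c_*)\,\eps^2\big((z+\alpha)^2+\beta+O(1/\xi)\big),\\
x_3&=\tfrac12k^2S'(\xi)S''(c_*)\,\eps^2\big((z+\alpha)^2+\beta+O(1/\xi)\big).
\end{align*}
We have $S(x_2)\to0$, and the derivatives in Definition~\ref{d_word} are $O(\eps)$ and $O(\xi^\rho\eps^2)$. So the move is defined. Differentiating the error terms in $(\alpha,\beta,\tau,\omega)$ costs at most a factor $O(n)$. Multiplying $x_3$ by $\kappa^m$ gives (i).

For (ii), write a variation in $\Pol_4$ as $\phi=\phi_0+k\psi$, with $\psi(0)=0$ and $(\phi_0,\psi)$ bounded. Put $y:=k\kappa^{-m\rho}z\sim\eps z$, so that $x_1=c+y$. The variation of $x_3$, divided by $k^2S'(\xi)$, is
\[
\frac{S'(x_2)}{S'(\xi)}\Big[S'(x_1)\big(\phi_0+k\psi(y/k)\big)+\psi(S(x_1))+\frac{\phi_0}k\Big]+\frac{\phi_0+k\psi(S(x_2))}{k^2S'(\xi)} .
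\]
In the last term, replace $\psi$ by its tangent line at the point $S(x_2)|_{y=0}$. The error is $O(\xi\eps^4)=o(\eps^3)$. By the scale invariance of $S$, what remains is a function $\Psi_n(y)$ which converges, on a fixed complex disc, to a function $\Psi$. This limit satisfies
\[\Psi(0)=\psi(z_1),\qquad \Psi'(0)=S''(c_*)\phi_0 .\]
When these two numbers vanish,
\[\Psi(y)=\psi'(0)\,y\,S'(c_*+y)+\big(\psi'(0)+\psi'(z_1)\big)\big(S(c_*+y)-z_1\big)+O(y^4).\]
The coefficients of $y^2$ and $y^3$ are then non-zero multiples of $3\psi'(0)+\psi'(z_1)$ and $4\psi'(0)+\psi'(z_1)$.

It follows that, for $i=2,3,4$, the first $i$ coefficients of $\Psi$ are independent forms on the pairs $(\phi_0,\psi)$ with $\deg\psi<i$. For $i=3$, test on $z(z-z_1)$. For $i=4$, use Hermite interpolation at $0$ and $z_1$. So for each $j<i$ there is a bounded such pair with $\Psi_n=y^j+O(y^i)$. After normalization, its image converges to $z^j$.

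Finally, for $i=1$ take $\phi=1$. The above variation is then $(1+o(1))/k+O(\eps)$, and $\eps=o(1/k)$.
\end{proof}

\begin{prop}\label{p_arcs}
Let $P$ be a saddle which is linked for all parameters in a neighborhood of $\{\rho_0\}\times I$, and let $1\le j\le5$. Then there are a word $W$ and a continuous family of connections $(W,x(t,\omega))$ from $P$ to $P$, at parameters $(\rho(t,\omega),\omega)$, for $(t,\omega)\in[-1,1]\times I$, such that:
\begin{enumerate}[(i)]
\item the equation $W(u,0)\in W^s_{\rm loc}(P)$ has rank two in $(u,\rho)$ along the family;
\item the angles $a_i$ with $i\ne j$ do not vanish, and if $j\le4$, then $a_j$ has opposite signs on the sides $t=\pm1$;
\item the orbit passes arbitrarily close to an affine map of large slope, and to the point $G_t$ of $\mathcal A_j$;
\item $\rho(t,\omega)$ is arbitrarily close to $\rho_0$, and for some affine function $\tau$, the number $\tau(\rho(t,\omega))$ is arbitrarily close to $\omega\log(|w(G_t)|/C(\omega))$.
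\end{enumerate}
\end{prop}
\begin{proof}
First let $P=0$. Choose the parity of $n$ according to the sign of $w(G_t)$. For fixed $\omega$, the limit map in Lemma~\ref{l_triple}(i) is a diffeomorphism from the space of $(\alpha,\beta,\tau)$ onto the set of quadratic maps with this sign. Put $W_0:=Z^{n_0}T_p\circ Z^mT_3$, with $n_0$ large and fixed. By Lemma~\ref{l_arcs}(i) and the implicit function theorem, for large $n$ the arc $\mathcal A_j$ gives a family of regular solutions of
\[W_0G_{\alpha\beta}\in\{g_0=g_1=0\}.\]
By Lemma~\ref{l_triple}(ii), the $i$-th angle is the product of a non-vanishing continuous function and $m_i(G_t)+o(1)$. This proves the four properties.

For a general $P$, let $W^+$ and $W^-$ be the words of its connections to and from $0$. Take
\[W:=W^-Z^hW_0Z^hW^+,\]
with $h$ large. The map $Z$ is diagonal and the angles of $W^\pm$ are non-zero. So, as $h\to\infty$, pieces of $Z^hW^+(W^u_{\rm loc}(P))$ converge in $C^1$ to any given compact part of $\Pol_2$, and the directions of the transported vectors $r_i$ converge to those of the saddle $0$. The same holds for the preimage of $W^s_{\rm loc}(P)$ under $W^-Z^h$ and for the transported covectors $\ell_i$. The convergence of the manifolds is also $C^1$ in the parameter. Hence the family found above persists, with the four properties.
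\end{proof}

\subsection{Lowering the spectrum}
Let $\mathcal S$ be the closure in $\mathcal C$ of the set of positive multiples of spectra of linked saddles with parameter in $U$. Let $e_1,\dots,e_5$ be the standard basis of $\R^5$.

\begin{lemm}\label{l_lower}
If $\sigma\in\mathcal S$, $1\le j\le4$ and $0<\delta<g(\sigma)/20$, then $\sigma-\delta(e_j-e_{j+1})\in\mathcal S$.
\end{lemm}
\begin{proof}
We may assume that $\sigma$ is a spectrum of a linked saddle $(P,F)$. Apply Proposition~\ref{p_arcs} with $I$ a point. By the intermediate value theorem, for each large $N$ there is a connection $(W,x_N)$ in the resulting family with
\[|a_j|=\alpha_N:=e^{-2\delta N}.\]
Its other angles are bounded away from $0$. Pass to a subsequence along which the parameters converge. The limit parameter is as close as we wish to the initial one. Since $\mathcal S$ is closed, we may again denote by $\sigma$ a spectrum of $P$ at the limit. We may also assume that $x_N$ and $Wx_N$ lie well inside $\mathcal B$. Note that $\eps_N=o(\alpha_N^2)$.

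Put $F':=F^NWF^N$. Given $(u,s)\in\mathcal B$, we look for a point $y$ with $s(y)=s$ and $u(F'y)=u$. By Lemma~\ref{l_passage}(i), this amounts to an equation
\[W(\bar u,0)-(0,\bar s)=O(\eps_N),\]
for the unknowns $\bar u=u(F^Ny)$ and $\bar s=s(WF^Ny)$. The bound on the right-hand side holds in $C^1$. The left-hand side vanishes at the connection, and there the inverse of its derivative is $O(1/|a_2|)=O(1/\alpha_N)$. As $\eps_N=o(\alpha_N^2)$, Newton's method gives a locally unique solution at distance $O(\eps_N/\alpha_N)=o(\alpha_N)$, whose derivative in $(u,s)$ is $o(1)$. Consequently
\begin{equation}\label{e_cross}
(u,s)\mapsto\big(u(y),s(F'y)\big)\quad\text{tends to }0\text{ in }C^1(\mathcal B).
\end{equation}
By Lemma~\ref{l_passage}(ii), and since all the errors are $o(\alpha_N)$,
\begin{equation}\label{e_ext}
\Lambda^iDF'(y)=M_i^{2N}a_i\big(r_i(u)\otimes\ell_i(s)+o(1)\big),\qquad i\le4 .
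\end{equation}

By~\eqref{e_cross}, $F'$ has a hyperbolic fixed point $P'$. Its stable and unstable manifolds contain graphs which cross $\mathcal B$ and converge in $C^1$ to those of $P$. By~\eqref{e_ext}, $\Lambda^iDF'(P')$ has a simple dominant eigenvalue $M_i^{2N}a_i(1+o(1))$ for each $i\le4$. Together with Lemma~\ref{l_passage}(iii), this shows that $P'$ is a saddle with spectrum
\[2N\big(\sigma-\delta(e_j-e_{j+1})+o(1)\big).\]

Since $\langle\ell_i(s),r_i(u)\rangle>1/2$ on $\mathcal B$, estimate~\eqref{e_ext} can be iterated along the orbits of $F'$ in $\mathcal B$. Hence, along the two graphs, the directions of $r_i'$ and $\ell_i'$ converge to those of $r_i$ and $\ell_i$. The connections between $P$ and $0$ therefore persist as connections between $P'$ and $0$, with non-zero angles. So $P'$ is linked.
\end{proof}

\begin{coro}\label{c_weak}
At some parameter of $U$, there is a linked saddle with $\sigma_3<-1000\,\sigma_1$.
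\end{coro}
\begin{proof}
The vector~\eqref{e_base} belongs to $\mathcal S$. The sum of its coordinates is $5-10\rho$, which is negative because the loop is dissipative. For small $\eta>0$, put
\[\sigma^*:=(2\eta,\ \eta,\ h+\eta,\ h,\ h-\eta)\in\mathcal C,\qquad h:=\tfrac13(5-10\rho)-\eta .\]
This vector has the same sum as~\eqref{e_base}. Its first four partial sums are smaller. For the fourth one, this is because $\frac13(5-10\rho)>1-4\rho$. So the difference between~\eqref{e_base} and $\sigma^*$ is a positive combination of the vectors $e_j-e_{j+1}$.

The segment between these two vectors lies in $\mathcal C$, and $g$ is bounded below near it. Thus finitely many applications of Lemma~\ref{l_lower}, staying close to the segment, show that $\sigma^*\in\mathcal S$.
\end{proof}

\subsection{An attracting fixed point}
Let $(P,F)$ be given by Corollary~\ref{c_weak}. Shrink $U$ so that its properties hold throughout $U$. We first find three connections from $P$ to $P$.

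By Proposition~\ref{p_arcs} with $j=5$, after shrinking $U$ again, there is a connection $W_3$ which exists throughout $U$, has non-zero angles, and passes close to $\mathcal A_5$.

Next we use $\mathcal A_1$. Fix $\rho_0$ so that the line $\rho=\rho_0$ meets $U$. By~\eqref{e_asymp}, as $l\to\infty$,
\[\omega\log\frac{|w(G_t)|}{C(\omega)}=2\pi l\rho_0+f(\omega)+o(1),\]
uniformly on the arc, where
\[f(\omega):=(3+\rho_0)\arctan(\rho_0/\omega)+\omega\log\big(2(\rho_0^2+\omega^2)^{-3/2}\big).\]
The function $f$ is analytic on $(0,\infty)$ and tends to $-\infty$ at infinity. So we can choose $\{\rho_0\}\times[\omega_-,\omega_+]\subset U$ with $f(\omega_-)\ne f(\omega_+)$. Take $l$ large and apply Proposition~\ref{p_arcs} with $j=1$. Call the word $W_1$.

By (iv), the two intervals $\rho([-1,1],\omega_\pm)$ are disjoint. Let $\rho_1$ lie between them. Since $a_2\ne0$, the connection is locally determined by the parameter, and so $t\mapsto\rho(t,\omega)$ is monotone. The parameters of the family thus fill a strip, which the line $\rho=\rho_1$ crosses from the side $t=-1$ to the side $t=1$. We obtain a segment $\{\rho_1\}\times I$ such that the connection $W_1$ exists and is transverse near this segment, and its angle $a_1$ has opposite signs at the two ends.

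Finally, apply Proposition~\ref{p_arcs} with $j=2$ along $\{\rho_1\}\times I$. Call the word $W_2$. We now have three simultaneous connections, indexed by $(t,\omega)\in[-1,1]\times I$. They are regular solutions of six equations in $(u_1,u_2,u_3,\lambda)\in\R^8$. The product of their angles $a_1$ has opposite signs on the two sides $\omega\in\partial I$. The product of their angles $a_2$ has opposite signs on the two sides $t=\pm1$.

Consider the word
\[\Phi:=F^NW_3F^NW_2F^NW_1 .\]
By Lemma~\ref{l_passage}(i), the equations for a fixed point of $\Phi$ converge in $C^1$, as $N\to\infty$, to those of the three connections. So for large $N$ there is a continuous family of fixed points of $\Phi$, indexed by the same rectangle, whose orbits and parameters are close to those of the connections.

Let $\Pi$ be the projection on the $u$-plane. In the product which gives $D\Phi$ at the fixed point, replace each $DF^N$ by $\Pi\,DF^N$. This defines an operator $J$ with values in the $u$-plane. By Lemma~\ref{l_passage}(ii),
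\[
\operatorname{tr}\Lambda^iJ=M_i^{3N}\big(a_i(W_1)a_i(W_2)a_i(W_3)+o(1)\big),\qquad i=1,2 .
\]
By the Poincar\'e--Miranda theorem, both traces vanish at some point of the rectangle. Fix this point, its parameter $\lambda_*\in U$, and its fixed point $P_*$. The restriction of $J$ to the $u$-plane is nilpotent, and so $J^3=0$.

Put $L:=e^{2\sigma_1N}$, so that $\|DF^N\|\le L$ and $e^{\sigma_3N/2}\le L^{-250}$. By Lemma~\ref{l_passage}(i), we have $DF^N-\Pi\,DF^N=O(L^{-249})$. Therefore
\[D\Phi^3(P_*)=J^3+O(L^{8-249})=o(1).\]
The map $\Phi^3$ is defined on the ball of radius $L^{-10}$ around $P_*$, where its second derivative is $O(L^{19})$. So $P_*$ is attracting, and its basin contains the ball of radius $L^{-20}$.

We also have $s(P_*)=O(L^{-250})$. As $P$ is linked, some word sends a piece of $\Pol_2$ to a surface transverse to $W^s_{\rm loc}(P)$. The iterates of this surface under $F$ accumulate on $\{s=0\}$, and hence they meet the basin of $P_*$.

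By Proposition~\ref{p_arcs}(iii), the orbit of $P_*$ under the moves of $\Phi$ contains a map $G_*$ close to an affine map of large slope, and also a map close to $\mathcal A_5$. Permute the moves of $\Phi$ cyclically so as to start at $G_*$. Then (a), (b) and (c) of Definition~\ref{d_good} hold. Thus $\lambda_*$ is good, and Proposition~\ref{p_good} is proved.\qed

\section{Proof of Theorem~\ref{t_stable}}\label{s_flows}
We have to pass from analytic maps of one variable to finitely smooth maps of two variables. For a word $\Phi$, let $\boldsymbol\Phi$ be the same word in $\mathbf Z$ and the $\mathbf T_p$. Put $\Gamma_*:=\Gamma_{G_*}$ and $I:=[-R/2,R/2]$. We write $\|\cdot\|_N$ for the largest supremum of a partial derivative of order at most $N$.

By the chain rule,
\[D\boldsymbol\Phi(\Gamma_*)\psi=\sum_lA_l\cdot\psi\circ H_l,\]
where $H_l(\zeta)$ is the argument of the $l$-th occurrence of $\Gamma_*$. Each $H_l$ is a composition of the maps $\zeta\mapsto\kappa^{-n\rho}\zeta$ and $\zeta\mapsto x_j(\re\zeta)^{\rho+i\omega}$ of Definition~\ref{d_word}. Take $D=I+i[-R',R']$ with $R'$ large. Then each $H_l$ is a contraction of $D$ into its interior. By increasing $R'$, we can assume that $\boldsymbol\Phi_1$ is defined on $D$ near $\Gamma_*$, and that each $\boldsymbol\Phi^j\boldsymbol\Phi_0$ is defined on $D$ near $\Gamma_{G_0}$. Choose $N\ge2$ so that
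\[\theta:=\sum_l\sup\|A_l\|\,\sup\|DH_l\|^N<1 .\]
The corresponding sum for $\boldsymbol\Phi^m$ is at most $\theta^m$.

\begin{lemm}\label{l_CN}
For every large $m$, and for $G$ close enough to $G_*$ in $C^N(I)$, we have $\|\Phi^mG-G_*\|_N\le\frac12\|G-G_*\|_N$.
\end{lemm}
\begin{proof}
Let $\mathcal L=D\Phi(G_*)$, acting on $C^N(I)$. In $(\mathcal L\psi)^{(N)}$, the terms which contain $\psi^{(N)}$ have total size at most $\theta\|\psi\|_N$, and the other terms define a compact operator. So the essential spectral radius of $\mathcal L$ is at most $\theta$. Also $\mathcal L^m\psi\to0$ for every polynomial $\psi$, by (a). Polynomials are dense, so the finite rank spectral projection for the eigenvalues of modulus at least $1$ vanishes. Hence $\|\mathcal L^m\|\to0$.

Now differentiate $\Phi^m(G_*+\psi)-G_*-\mathcal L^m\psi$ at most $N$ times. The only terms which are not $O(\|\psi\|_N^2)$ come from evaluating $\psi^{(N)}$ at displaced points. Their sum is at most $2\theta^m\|\psi\|_N$.
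\end{proof}

Replace $\Phi$ by a power, so that the lemma holds with $m=1$, $\theta<1/4$ and $\|DH_l\|<1/4$. Fix a small $\delta>0$. Suppose that $\|\Gamma-\Gamma_*\|_N\le\delta$ and that $\lambda$ is near $\lambda_*$. Write $\Gamma=(X,Y)$ and $\boldsymbol\Phi\Gamma=(\tilde X,\tilde Y)$. By the chain rule, there is a constant $C_1>\sup\|D^{N+1}\Gamma_*\|$ such that
\begin{equation}\label{e_LY}
\sup\|D^{N+1}\boldsymbol\Phi\Gamma\|\le\tfrac12\sup\|D^{N+1}\Gamma\|+C_1 .
\end{equation}

The function $\tilde Y$ is $Y$ composed with a $\frac12$-contraction. So $\sup|\tilde Y|\le\sup|Y|$ and $\sup\|D\tilde Y\|\le\frac12\sup\|DY\|$. The function $\tilde X(\zeta)$ is a function of $\Gamma(\kappa^{-n\rho}\zeta)$, for some $n$, with bounded derivative. By (a), $\partial_1X$ and $\partial_1\tilde X$ are bounded away from $0$, where $\partial_1,\partial_2$ are the derivatives in $\re\zeta,\im\zeta$. Hence, for some constant $C_2$,
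\[\sup\Big|\frac{\partial_2\tilde X}{\partial_1\tilde X}\Big|\le\sup\Big|\frac{\partial_2X}{\partial_1X}\Big|+C_2\sup\|DY\| .\]
It follows that $\boldsymbol\Phi$ does not increase the quantity
\[\Delta(\Gamma):=\sup|Y|+\sup|\partial_2X/\partial_1X|+2C_2\sup\|DY\| .\]

We claim that, for small $\eta'$ and $|\lambda-\lambda_*|\le\eta'$, the set
\[\mathcal K:=\{\Gamma:\ \|\Gamma-\Gamma_*\|_N\le\delta,\ \ \sup\|D^{N+1}\Gamma\|\le2C_1,\ \ \Delta(\Gamma)\le\eta'\}\]
is mapped into itself by $\boldsymbol\Phi$. Only the first inequality remains to be checked. Let $\tilde G$ be the image of $X|_I$ under $\Phi$ at the parameter $\lambda_*$. The maps $\boldsymbol\Phi\Gamma$ and $\Gamma_{\tilde G}$ are $O(\eta')$-close in $C^0$. By~\eqref{e_LY} they are bounded in $C^{N+1}$, independently of $\eta'$. By interpolation they are $\delta/2$-close in $C^N$ when $\eta'$ is small. Lemma~\ref{l_CN} then proves the claim.

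By (b), $\boldsymbol\Phi^j\boldsymbol\Phi_0\Gamma_{G_0}$ is in the $C^{N+1}$-interior of $\mathcal K$ for some $j$. So if $\eta$ is small, a field as in the theorem has transitions $\Gamma_n\in\mathcal K$ with scales $t_n\to0$.

By (c), the map $\boldsymbol\Phi_1\Gamma_*\circ E$ has a hyperbolic attracting fixed point $(x,0)$ with $x>0$. As $\delta$ is small, each $\boldsymbol\Phi_1\Gamma_n\circ E$ has one nearby. This is a Poincar\'e map of the flow. So the flow has a sink which crosses the entry section at a distance of order $t_n$ from $\{x=0\}$. A periodic orbit crosses this section finitely many times. Hence infinitely many of these sinks are distinct.\qed

\section{Conclusions}
We have shown that $\mathcal N$ has non-empty interior near every dissipative Shilnikov loop. Any family which passes through this interior has an open set of Newhouse parameters, and so does every nearby family. For dissipative flows, the Newhouse parameters can thus robustly have full Hausdorff dimension and positive Lebesgue measure. The sinks make an unbounded number of turns around the loop, so they are not of the bounded complexity considered in~\cite{TLY}.

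The equilibrium is essential in our argument, because it provides the same non-linearity $S$ at every scale. We do not settle whether Newhouse parameters have measure zero in typical families of area-contracting surface diffeomorphisms, such as the H\'enon family. We also give no bound on $r$, nor on the size of the open sets, which should be extremely small.

\appendix
\section{Proof of Theorem~\ref{t_entry}}\label{s_app}
We fix a $C^\infty$ linearizing chart in which the loop leaves through $\{x=1\}$. We only use the following perturbations. Given an affine map of $\C$ close to the identity, cut it off outside a fixed small neighborhood of $0$, and realize it in a flow box just after the exit section. We say that we \emph{insert} this map. Near $0$, the transition along the separatrix is then precomposed with it.

Changing the scale by a bounded factor rotates $\zeta$ by an arbitrary angle. So the transition $(X,Y)$ along a loop can always be \emph{normalized}: $X(0)=Y(0)=0$ and $DX(0)=\alpha\re$, with $\alpha>0$.

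We first make the transition very close to a map of rank one, by a long passage near a strongly dissipative periodic orbit. Then we use a triple loop. Below, $\vartheta_0>0$ is fixed and arbitrarily small, and $|\vartheta|\le\vartheta_0$.

\subsection{A strongly dissipative cycle}
\begin{lemm}\label{l_cycle}
By an arbitrarily small insertion, we can create a saddle periodic orbit $Q$ such that the separatrix of $O$ lies in $W^s(Q)$, and $W^u(Q)$ has a transverse intersection with $W^s(O)$. The multipliers of $Q$ can be taken arbitrarily close to $4$ and $0$.
\end{lemm}
\begin{proof}
Let $t=\kappa^{-j}$, with $j$ large. Insert $\zeta\mapsto e^\vartheta(\zeta+t^\rho c)$ in the normalized transition, with $c$ real and bounded, and apply $\mathbf Z^j$. Put $k:=\alpha e^\vartheta t^{\rho-1}\to\infty$ and $b:=kt^\rho\to0$. The return map $\Gamma\circ E$ has the form
\[(x,y)\mapsto\big(kA(x,y),\ t^\rho B(x,y)\big).\]
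On compact subsets of $\{x>0\}$, the function $A$ converges smoothly to $c+\re E$, and $B$ converges smoothly to $\mathsf L(E+c)$, where $\mathsf L$ is a real linear form independent of $\re$.

Let $x_-$ be a local minimum of $S$, and $z_-:=S(x_-)<0$. The limit of $\partial_yA(x_-,0)$ is $-\im E(x_-,0)\ne0$. Use the coordinate $v=\pm y/t^\rho$, and denote the return map by $f=(f_1,f_2)$. We choose the sign so that $\partial_vf_1<0$ near $x_-$. By the implicit function theorem, we can choose $c=c(\vartheta)\to-z_-$ so that $f$ has a fixed point $Q=(x_Q,v_Q)$, with $x_Q\to x_-$ and $\partial_xf_1(Q)=4$. For $x_Q\le x\le x_Q+\delta$, with $\delta$ small and fixed, and for bounded $v$, we have
\[
\partial_xf_1\ge3,\qquad \partial_vf_1\asymp-b,\qquad \partial_xf_2=O(1),\qquad\partial_vf_2=o(1),\qquad 0<\det Df=O(b).
\]
The determinant is positive because the manifold is orientable. This gives the claim on the multipliers.

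The spiral $E(\cdot,0)$ meets the line $\{\re\zeta=z_-\}$ at points with arbitrarily large imaginary parts of both signs. So we can fix $x'>x_-$ such that $S(x')=z_-$, $S'(x')\ne0$, and the limit of $f_2(x',0)$ is larger than that of $v_Q$.

The estimates show that a cone $|dv|\le C|dx|$ is invariant and expanded. So $W^u(Q)$ contains a bounded $C$-Lipschitz graph over $[x_Q,x_Q+\delta]$. Its image is such a graph over an interval of length of order $k$, which contains $x'$. Along this graph and near $x'$, we have $f_1=k(S(x)-z_-+o(1))$ in $C^1$. Hence the next image crosses $\{x=0\}\subset W^s(O)$ transversally.

Now consider an arc of $W^s(Q)$ starting at $Q$, which is a graph $x=\chi(v)$, $v\ge v_Q$, with $0\le\chi'=O(b)$. Its preimage is given by $\Xi:=f_1-\chi\circ f_2=0$, and we have $\partial_x\Xi\ge2$ and $\partial_v\Xi\asymp-b$. So the preimage is a graph of the same kind. Along it, $df_2/dv=\det Df/\partial_x\Xi$ is positive and $O(b)$. Each pullback is therefore much longer, and $W^s(Q)$ contains such a graph over any prescribed bounded interval $[v_Q,C']$. Pull it back once more near $(x',0)$, in the coordinates $(x,y)$. The equation converges to $\re E=z_-$. Thus $W^s(Q)$ contains a graph $x=\chi_1(y)$, close to $x'$, over a fixed interval around $y=0$.

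The separatrix first reaches the entry section at $(x_0,o(1))$, where $x_0\sim k|z_-|$. As $t^\rho x_0^\rho\to0$, it next reaches it at
\[\big(kx_0^\rho(\cos(\omega\log x_0)+o(1)),\ o(1)\big).\]
Moreover $\omega\log x_0=2\pi j(1-\rho)+\omega\vartheta+\mathrm{const}+o(1)$. Since $\rho$ is irrational, for infinitely many $j$ the cosine has opposite signs at $\vartheta=\pm\vartheta_0$ and is bounded away from $0$ there. For some intermediate $\vartheta$, the above point lies on the graph of $\chi_1$.
\end{proof}

\begin{coro}\label{c_flat}
Let $C_*>0$. Arbitrarily close to $V$, and for arbitrarily large $M$, there is a field with a loop whose normalized transition $\Gamma$ is defined for $|\zeta|\le1/M$ and satisfies there
\[\|\Gamma\|_N\le M,\qquad\alpha\ge1,\qquad|\det D\Gamma|\le M^{-C_*}.\]
The later exit points of this loop avoid a neighborhood of $0$ which does not depend on $M$.
\end{coro}
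\begin{proof}
Start from the cycle of Lemma~\ref{l_cycle}. By the inclination lemma, inserting a small translation produces a loop which makes $n$ turns near $Q$, for any large $n$. Its transition is the composition of $f^n$ near $Q$ with two bounded maps. In an adapted norm, $\|Df\|<5$ near $Q$. Take $M=5^{(N+1)n}$. The first bound follows for large $n$. The second follows from the transversality of $W^u(Q)$ and $W^s(O)$. The third holds if the stable multiplier of $Q$ was chosen small enough.
\end{proof}

\subsection{The triple loop}
Let $\Gamma$ be given by Corollary~\ref{c_flat}. The constant $C_*$ will be chosen at the end, in terms of $N$ and $\rho$ only. Since $\rho$ is irrational, we can choose $t=\kappa^{-j}\asymp M^{-10}$ so that $\omega\log(\alpha t^\rho z_1)$ is $\omega\vartheta_0/10$-close to $\pi/2$ modulo $2\pi$.

Insert $\zeta\mapsto e^\vartheta\zeta+\mu$, with $\mu$ real and chosen so that the new transition satisfies $X(0)=tc$. We let $(\vartheta,c)$ vary in the rectangle $|\vartheta|\le\vartheta_0$, $|c-c_*|\le\delta$, where $\delta$ is fixed and small compared with $\vartheta_0$. Let $(\tilde X,\tilde Y)$ be the image of the new transition under $\mathbf T_3$.

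Put $a:=\alpha e^\vartheta$. The successive exit points have modulus $O((Mt^\rho)^\rho)=o(1/M)$. So, as $M\to\infty$, the successive entry points of the separatrix have $y=o(1)$, and
\[
x_1=tc,\qquad x_2=at^\rho\big(S(c)+o(1)\big),\qquad \tilde X(0)=ax_2^\rho\big(\cos(\omega\log x_2)+o(1)\big).
\]
Thus $\tilde X(0)$ has opposite signs on the sides $\vartheta=\pm\vartheta_0$, and its modulus there is at least $t$. Since $Mx_1$ and $Mx_2$ tend to $0$, the derivative of $Y$ is negligible in the chain rule on the sides $c=c_*\pm\delta$. There we get
\[\partial_1\tilde X(0)=a^3t^{\rho-1}S'(c)S'(x_2)\,(1+o(1)).\]
This has opposite signs on these two sides, and its modulus tends to infinity.

There is $C_3$, depending only on $N$, such that $(\tilde X,\tilde Y)$ is defined for $|\zeta|\le M^{-C_3}$ and has $C^N$-norm at most $M^{C_3}$ there. Let $e$ be a unit vector in the kernel of $DX(0)$. Its direction tends to the imaginary axis. By the bound on the determinant, $|D\Gamma(0)e|=O(M^{-C_*})$. So, after increasing $C_3$,
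\[|D\tilde X(0)e|\le M^{C_3-C_*}.\]

Take $K=\kappa^m\asymp M^{C_4}$, with $C_4>10$ and $(2\rho-1)C_4>C_3$. Take $C_*>C_3+C_4$. Write $G_0=g_0+g_1z$. By the Poincar\'e--Miranda theorem, at some point of the rectangle
\[K\tilde X(0)=g_0,\qquad K^{1-\rho}\,\partial_1\tilde X(0)=g_1 .\]
Consider the transition $\mathbf Z^m(\tilde X,\tilde Y)$. At $0$, its first component has value $g_0$, derivative $g_1$ along the real axis, and derivative $o(1)$ along $e$. On $D$, its derivatives of orders $2$ to $N$ are $O(K^{1-2\rho}M^{C_3})=o(1)$. Its second component tends to $0$ in $C^N(D)$. So this transition converges to $\Gamma_{G_0}$ in $C^N(D)$, and its scale tends to $0$.\qed

\end{document}
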